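\documentclass[12pt,reqno]{amsart}

\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[A Dual Cascade from Exact Rossby Wave Resonances]{A Dual Cascade from Exact Resonances of Rossby Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the weakly nonlinear limit, the Charney-Hasegawa-Mima equation on a square torus keeps only the exact resonances between Rossby waves. These are the rational points of a quintic surface, and they are very sparse. We prove that they can nevertheless carry out a complete dual cascade. Every Rossby wave with a rational wavevector off the coordinate axes has arbitrarily small periodic perturbations that converge, under the limiting dynamics, to steady states with almost all of the energy in arbitrarily long, nearly zonal waves and almost all of the enstrophy in arbitrarily short waves. A similar statement holds for fields with a diffuse spectrum and arbitrary phases. We also show that the limiting equation is globally well-posed for data of finite enstrophy, and that its generic solution in $H^s$ is unbounded for every $s>0$. Finally, we prove Kopp's conjecture that every nonzero zonal wavenumber occurs in infinitely many primitive triads.
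\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

This paper shows that exactly resonant triads of Rossby waves can move almost all of the energy of a flow to large, nearly zonal scales, and almost all of its enstrophy to small scales. The proof combines arithmetic with finite-dimensional dynamics. Rational points on elliptic curves supply long chains of triads that excite no other waves, and an adiabatic argument drives a wave from one end of such a chain to the other.

\subsection{Rossby Wave Turbulence}

Two-dimensional flows are expected to send energy to large scales and enstrophy to small scales \cite{Fj,Kr}. This is the \textit{dual cascade}. On a rotating planet the large scales take the form of east-west, or \textit{zonal}, jets \cite{Rh}. Wave turbulence theory explains both effects through resonant interactions of three Rossby waves; see the survey \cite{CNQ}.

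That theory treats wavevectors as continuous. In a periodic box they lie on a lattice, and as the amplitude tends to zero only exact resonances survive \cite{YY}. The resonance condition is then a Diophantine equation with few solutions. Transfer across scales in discrete wave systems is therefore commonly attributed to near-resonances, which require the amplitude to exceed a threshold \cite{HCB}, and the regime below the threshold has been called frozen turbulence \cite{PZ}. Kuksin and Maiocchi \cite{KM} proved a result of this kind. For all but countably many aspect ratios of the box, the resonant interactions conserve every Sobolev norm, and the randomly forced limit equation has no cascade. Their analysis excludes the square box, and they left open the existence of cascades when the whole box becomes large.

For the square box, the triads were classified by Bustamante and Hayat \cite{BH} and parametrized by Kopp \cite{Kopp} and by Hayat et al.\ \cite{HAWB}. The last paper also states bounds for the spread of scales within one triad. Kishimoto and Yoneda \cite{KY} found an infinite connected cluster of triads. These works describe which waves can interact. We ask what the interactions can accomplish.

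\subsection{The CHME and Its Resonant Limit}

We consider the Charney-Hasegawa-Mima equation (CHME) with infinite deformation radius,
\begin{equation}\label{CHME}
\partial_t\zeta+\beta\,\partial_x\psi+\partial_x\psi\,\partial_y\zeta-\partial_y\psi\,\partial_x\zeta=0,\qquad \zeta=\Delta\psi,
\end{equation}
on the square torus $\T_L^2=(\R/2\pi L\Z)^2$, where $L$ is a positive integer. Functions on the torus are real and have mean zero. We write $\zeta_k$, $k\in L^{-1}\Z^2$, for the Fourier coefficients of $\zeta$, and set $\|\zeta\|_s^2=\sum|k|^{2s}|\zeta_k|^2$. As for the Euler equation, initial vorticity in $H^s$ with $s>1$ gives a unique global solution $\zeta^\beta$. It conserves the \textit{energy} $\|\zeta\|_{-1}^2$ and the \textit{enstrophy} $\|\zeta\|_0^2$.

For $k=(a,b)$, put
\[
\kappa(k)=a,\qquad \Omega(k)=\frac{a}{a^2+b^2}.
\]
The Rossby wave with wavevector $k$ has angular frequency $-\beta\Omega(k)$. The amplitudes $v^\beta_k=e^{-i\beta\Omega(k)t}\zeta^\beta_k$ satisfy
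\begin{equation}\label{full}
\dot v^\beta_k=-\sum_{p+q=k}\frac{p\times q}{|p|^2}\,e^{i\beta t(\Omega(p)+\Omega(q)-\Omega(k))}\,v^\beta_pv^\beta_q .
\end{equation}
Their limit as $\beta\to\infty$ is governed by the \textit{resonant system}
\begin{equation}\label{RS}
\dot v_k=-\sum_{\substack{p+q=k\\ \Omega(p)+\Omega(q)=\Omega(k)}}\frac{p\times q}{|p|^2}\,v_pv_q .
\end{equation}

If $\zeta$ solves (\ref{CHME}), then $\rho\,\zeta(\lambda x,\lambda y,\rho t)$ solves it with $\rho\lambda\beta$ in place of $\beta$. So large $\beta$ is the same as small amplitude, and any statement about $\T_L^2$ can be moved to $\T_1^2$. The system (\ref{RS}) is invariant under both scalings.

\subsection{Resonant Triads}

A wavevector $(a,b)$ is \textit{zonal} if $a=0$ and \textit{oblique} if $ab\neq0$. Since $k$ and $-k$ describe the same real wave, we represent nonzonal waves by points of
\[
\Hp=\{k\in\Q^2:\kappa(k)>0\},
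\]
which we call \textit{modes}. A \textit{triad} is a set $\{p,q,p+q\}\subset\Hp$ with $\Omega(p)+\Omega(q)=\Omega(p+q)$. Its three members are necessarily distinct.

A trigonometric polynomial is \textit{free} if its wavevectors are rational and oblique, and no triad contains two of its modes. A single wave $\cos(ax+by)$ with $a,b\in\Q^\times$ is the basic example.

\subsection{Results}

We choose the unit of length so that the given flow has wavevectors $|k|\geq1$. The cusp
\[
J_\eps=\{k: |k|\leq\eps,\ |\kappa(k)|\leq4|k|^3\}
\]
consists of long waves whose velocity is within an angle $O(\eps^2)$ of the east-west direction. Call a vorticity field \textit{$\eps$-separated} if more than a fraction $1-\eps$ of its energy lies in $J_\eps$, and more than a fraction $1-\eps$ of its enstrophy lies in $\{|k|\geq1/\eps\}$. Our main result is the following.

\begin{thm}\label{main}
Let $f\neq0$ be a free trigonometric polynomial with wavevectors $|k|\geq1$, and let $0<\eps<1$. There are an integer $L$ and a trigonometric polynomial $g$ on $\T_L^2$ with
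\begin{equation}\label{close}
\sum_k |k|^{-1}e^{|k|}\,|g_k-f_k|<\eps
\end{equation}
and with the following properties.
\begin{enumerate}
\item[(a)] The solution of the resonant system with initial value $g$ converges exponentially, as $t\to+\infty$, to an $\eps$-separated steady state.
\item[(b)] There is a time $T$ such that, for every $T'>T$ and all sufficiently large $\beta$, the solution of the CHME with initial vorticity $g$ is $\eps$-separated at all times in $[T,T']$.
\end{enumerate}
\end{thm}

Condition (\ref{close}) says that the velocity is perturbed by a small amount in an analytic norm. Neither $g$ nor $L$ depends on $\beta$. Hence, for fixed $\beta$, the same profile cascades at \textit{every} sufficiently small amplitude. There is no threshold.

Wave turbulence is usually studied for data spread over many modes. Such data are almost free, whatever their phases.

\begin{cor}\label{diffuse}
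For every $\Gamma>1$ and $0<\eps<1$, the following holds when $N$ is large enough. Let $f$ be any function on $\T_N^2$ with wavevectors in $1\leq|k|\leq\Gamma$ such that
\[
\sum|f_k|^2=1,\qquad \sum|f_k|^4\leq\Gamma N^{-2}.
\]
Then there is a trigonometric polynomial $g$ on a larger square torus, with $\|g-f\|_0+\|g-f\|_{-1}<\eps$, for which \textup{(a)} and \textup{(b)} hold.
\end{cor}

The next two theorems concern the fixed torus $\T_1^2$. By a solution of (\ref{RS}) we mean a function $v$, locally bounded in time with values in $L^2$, whose Fourier coefficients satisfy (\ref{RS}).

\begin{thm}\label{wp}
For every $g\in L^2(\T_1^2)$, the resonant system has a unique global solution $v$ with $v(0)=g$. It conserves energy and enstrophy, and it has the following properties.
\begin{enumerate}
\item[(i)] If $g$ is a trigonometric polynomial, the wavevectors of $v(t)$ lie in a finite set independent of $t$.
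\item[(ii)] For any other solution $v'$ and any $s>0$,
\[
\|v(t)-v'(t)\|_{-1}\leq e^{8\|g\|_0|t|}\|g-v'(0)\|_{-1},\qquad
\|v(t)\|_s\leq e^{C_s\|g\|_0|t|}\|g\|_s .
\]
\item[(iii)] If $g\in H^s$ with $s>1$ and $\zeta^\beta(0)=g$, then $v^\beta\to v$ in $C([0,T];L^2)$ as $\beta\to\infty$, for every $T$.
\end{enumerate}
\end{thm}

Part (i) says that a dense set of data never reaches arbitrarily small scales. This behavior is exceptional.

\begin{thm}\label{generic}
For each $s>0$, the data $g$ for which $\sup_{t\geq0}\|v(t)\|_s=\infty$ form a dense $G_\delta$ subset of $H^s(\T_1^2)$. If $s>1$, such data satisfy $\sup_{t\geq0}\|\zeta^\beta(t)\|_s\to\infty$ as $\beta\to\infty$.
\end{thm}

The coordinates that we use on the resonance curves also give a short proof of a conjecture of Kopp \cite[Conjecture 1.6]{Kopp}.

\begin{thm}\label{vertical}
For every integer $a\neq0$, there are infinitely many integers $b$ coprime to $a$ such that $(a,b)$ belongs, up to sign, to a triad in $\Z^2$. In particular, every vertical line other than the axis contains infinitely many primitive resonant wavevectors.
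\end{thm}

\subsection{Discussion}

To our knowledge, Theorem \ref{main} is the first proof that exact Rossby resonances can move a fixed fraction of the energy or of the enstrophy across arbitrarily many scales.

Obliqueness cannot be dropped from the theorem. Zonal amplitudes are constant under (\ref{RS}), as Longuet-Higgins and Gill \cite{LG} observed. The same is true when $b=0$, because such wavevectors lie in no triad \cite{KY}. The shape of $J_\eps$ is also the expected one. The resonant system conserves the \textit{zonostrophy} $\sum a^2(a^2+5b^2)|k|^{-10}|v_k|^2$ (see \cite{Balk,CNQ}), which confines most of the energy to a cusp $|a|\leq C|k|^3$. This invariant says where the energy must go if it reaches large scales. Theorem \ref{main} says that nearly all of it can get there.

In our solutions, a wave $(a,b)$ emits a long sequence of very long, nearly zonal waves. Each emission removes a little energy and increases $b$, while $a$ barely changes. This is a discrete, coherent counterpart of the nonlocal transfer proposed for the kinetic equation by Balk, Nazarenko, and Zakharov \cite{BNZ}. There are two difficulties.

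The first is arithmetic: every step must be exactly resonant, and there must be no unwanted resonances. The key input is Kopp's theorem that the waves resonating with a given oblique wave form an elliptic curve of positive rank. The plan of building a closed resonant set from dense rational points comes from the work of Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} on the cubic Schr\"odinger equation, where the curves are circles. See \cite{Chen} for a recent development in that setting.

The second difficulty is dynamical. When a wave decays within an isolated triad, the two products recombine, so the steps cannot simply be performed one after another. We run the whole chain at once. The solution creeps along a line of equilibria on which the intermediate waves are nearly empty, much like the dark states used for population transfer in quantum optics \cite{BTS}. The first step is an absorption, arranged so that both of its inputs run out together. This makes the transfer permanent.

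For Theorem \ref{wp} we use an estimate in the spirit of the restricted convolution lemma of Babin, Mahalov, and Nicolaenko \cite{BMN}, proved by the method of Zygmund \cite{Zyg}. The averaging argument is standard \cite{Sch}; see \cite{YY} for the viscous equation. The superposition of rescaled solutions in Theorem \ref{generic} follows Hani \cite{Hani}.

\subsection{Questions and Further Work}

The solutions in Theorem \ref{main} are carefully prepared, and we give no useful bound on $L$ or $T$ in terms of $\eps$. We make no claim about stationary statistics of the forced equation, or about the CHME at fixed $\beta$ as $t\to\infty$. Kopp's companion conjecture on horizontal lines \cite[Conjecture 1.5]{Kopp} is not addressed here. The following question lies between Theorems \ref{wp}(i) and \ref{generic}.

\begin{que}
Is there a $C^\infty$ solution of \textup{(\ref{RS})} on $\T_1^2$ with an unbounded Sobolev norm?
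\end{que}

%%%%%%%%%%%%%%%%%%%%

\section{The Resonance Curves}

\subsection{Geometry of a Fiber}

For nonzonal $k=(a,b)$, let
\[
C(k)=\{q\in\R^2\setminus\{0,k\}:\Omega(q)+\Omega(k-q)=\Omega(k)\}\cup\{0,k\}.
\]
With $q=(x,y)$, this is the real locus of the quartic
\begin{equation}\label{quartic}
x\,|k|^2\left(|k|^2-2k\cdot q\right)=a\,|q|^2\left(|q|^2-2k\cdot q\right).
\end{equation}
These curves are the fibers of Kopp's elliptic surface.

Identify $\R^2$ with $\C$, so that $\Omega(k)=\re(1/k)$, and substitute $q=k(1+\sigma)/2$ with $\sigma=\xi+i\eta$. The resonance condition becomes $\re\frac{3+\sigma^2}{k(1-\sigma^2)}=0$, and (\ref{quartic}) becomes
\begin{equation}\label{cassini}
a\left((\xi^2+\eta^2)^2+2(\xi^2-\eta^2)-3\right)=8b\,\xi\eta .
\end{equation}

\begin{prop}\label{curves}
The quartic \textup{(\ref{quartic})} is irreducible over $\C$, and $C(k)$ is a smooth closed loop. If $k\neq k'$ are nonzonal, then $C(k)\cap C(k')$ has at most $16$ points. If $k$ is rational and oblique, the rational points are dense in $C(k)$.
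\end{prop}

\begin{proof}
Equation (\ref{cassini}) reads $(\sigma^2-c)(\bar\sigma^2-\bar c)=r^2$, with $c=-1+2ib/a$ and $r=2|k|/|a|$. Treat $\sigma$ and $\bar\sigma$ as independent variables. The function $c+r^2/(\bar\sigma^2-\bar c)$ has simple poles, so it is not a square, and irreducibility follows. Since $r>|c|$, the circle $|z-c|=r$ surrounds the origin. Its preimage under squaring is therefore a single smooth loop.

The loop $C(k)$ has center of symmetry $k/2$, so it determines $k$. The second assertion now follows from B\'ezout's theorem.

For $a,b\in\Q^\times$, Kopp \cite[Theorems 1.3 and 1.4]{Kopp} proved that the quartic is birational over $\Q$ to the elliptic curve
\[
E:\quad W^2=Z^3+(a^2-2b^2)Z^2+(a^2+b^2)^2Z,
\]
and that $E(\Q)$ has a point of infinite order.\footnote{Here is a direct check of the last fact. Scale $a,b$ to be coprime integers. The double of the point $(4b^2,2b(a^2+3b^2))$ has $Z=\left(\frac{(a^2+b^2)^2-16b^4}{4b(a^2+3b^2)}\right)^2$. Integrality would force $b=\pm1$ and $a^2+3\mid12$. But then $Z=9/16$ or $49/16$. By the Nagell-Lutz theorem, the point is not torsion.} The cubic has only one real root, so $E(\R)$ is a circle group. Every infinite subgroup of a circle is dense.
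\end{proof}

\subsection{Closed Sets of Modes}

A finite set $S\subset\Hp$ is \textit{closed} if every triad with two members in $S$ is contained in $S$. The modes of a free trigonometric polynomial form a closed set containing no triad. In the next lemma, vectors are identified with the modes they represent.

\begin{lem}\label{extend}
Let $S$ be closed and let $k\in S$ be oblique. For all but finitely many rational $q\in C(k)$, the modes $q$ and $k-q$ are oblique and not in $S$, the set $S'=S\cup\{q,k-q\}$ is closed, and $\{k,q,k-q\}$ is the only triad in $S'$ that is not contained in $S$.
\end{lem}

\begin{proof}
The first two requirements exclude finitely many points, by Proposition \ref{curves}. Consider a triad with two members in $S'$. If both are in $S$, the triad lies in $S$.

Suppose that it contains $q$ and some $k'\in S$. Then $q\in C(\pm k')$ for one choice of sign, and the third member is $\pm k'-q$ with the same sign. If $\pm k'=k$, this is the intended triad. Otherwise $q$ lies in the finite set $C(k)\cap C(\pm k')$, which we exclude. The same argument applies to $k-q$, which also lies on $C(k)$.

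Finally, suppose that the triad contains $q$ and $k-q$ but is not the intended one. Then
\[
\Omega(q)+\Omega(q-k)+\Omega(k-2q)=0 .
\]
At the point $q=(0,2b)$ of $C(k)$, the left side equals $a/(a^2+9b^2)-a/(a^2+b^2)\neq0$. Since the quartic is irreducible, this equation has only finitely many solutions on it.
\end{proof}

\subsection{A Crude Count}

The following bound is used only for Corollary \ref{diffuse}, where any exponent less than $2$ would do. We use a theorem of Heath-Brown \cite[Theorem 5]{HB}: an irreducible curve of degree $d$ in $\Pj^3$ has $O_{d,\theta}(H^{2/d+\theta})$ rational points of height at most $H$, for every $\theta>0$, uniformly in the curve.

\begin{lem}\label{count}
For every $\theta>0$, there are $O_\theta(N^{7/4+\theta})$ triads in $\Z^2$ whose members have length at most $N$.
\end{lem}

\begin{proof}
Change one sign so that the triad is given by $z_1,z_2,z_3\in\Z[i]$ with $\sum z_j=0$ and $\re\sum1/z_j=0$. Write $z_j=dw_j$ with $d\in\Z[i]$ and the $w_j$ pairwise coprime. Put $\Pi=w_1w_2w_3$ and $Q=w_1^2+w_1w_2+w_2^2$. Then $Q$ is nonzero and coprime to $\Pi$, and $\sum1/z_j=-Q/(d\Pi)$. The resonance condition is
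\begin{equation}\label{quintic}
d\,\Pi\,\bar Q+\bar d\,\bar\Pi\,Q=0 .
\end{equation}
We count solutions with $H\leq\max|w_j|<2H$, so that $|d|\leq N/H$. The $w_j$ determine the real line through $d$, which gives the bound $O(H^4\cdot N/H)$.

For a second bound, note that $d'=d\bar Q/Q$ is a Gaussian integer by (\ref{quintic}), and that $|d'|=|d|$. There are $O(N^{2+\theta}/H^2)$ pairs $(d,d')$. Fix one, and regard $(w_1,w_2)$ as a primitive vector in $\Z^4$. It lies on the quintic (\ref{quintic}) and on the smooth real quadric $d\bar Q=d'Q$. The map $w\mapsto iw$ preserves the quadric and multiplies $\Pi\bar Q$ by $i$, so the quadric is not contained in the quintic. They meet in a curve of degree at most $10$, and its nonlinear components contribute $O(H^{1+\theta})$ points.

We claim that a line on the quintic contains at most one of the projective points being counted. Otherwise we may parametrize it by $z_j=\alpha_j(t-t_j)$, $t\in\R$, where $(\alpha_1,\alpha_2,\alpha_3)$ is one of our triples. Then, identically in $t$,
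\[
\sum_{j=1}^3\left(\frac{1/\alpha_j}{t-t_j}+\frac{1/\bar\alpha_j}{t-\bar t_j}\right)=0 .
\]
Since $\sum z_j=0$, the $t_j$ are all distinct or all equal. If they are distinct, conjugation must permute them, so some $t_j$ is real. The residue there gives $\re\alpha_j=0$, which is excluded. If they are equal, their value is not real, because the line is not a point. Then $\sum1/\alpha_j=0$, contrary to $Q\neq0$. This proves the claim.

The count is thus $O(\min(NH^3,N^{2+2\theta}/H))$. Summing over dyadic $H$ and decreasing $\theta$ gives the lemma.
\end{proof}

%%%%%%%%%%%%%%%%%%%%

\section{The Resonant System}

\subsection{Three-Wave Equations}\label{threewave}

The two terms $(p,q)$ and $(q,p)$ in (\ref{RS}) have combined coefficient $(p\times q)(|p|^{-2}-|q|^{-2})$. If $p+q$ is zonal, resonance forces either $\kappa(p)=\kappa(q)=0$ or $|p|=|q|$, and this coefficient vanishes. Hence zonal amplitudes are constant. It follows that, for a closed set $S$, the functions with wavevectors in $S\cup-S$ form an invariant subspace. On this subspace the vector field is a sum over the triads in $S$.

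Let $k=p+q$ be a triad. The resonance condition can be written as $\kappa(p)(|p|^{-2}-|k|^{-2})=\kappa(q)(|k|^{-2}-|q|^{-2})$. So there is a number $\nu$ with
\[
|p|^{-2}-|k|^{-2}=\nu\kappa(q),\quad |k|^{-2}-|q|^{-2}=\nu\kappa(p),\quad |p|^{-2}-|q|^{-2}=\nu\kappa(k).
\]
In the variables $z_k=v_k/\sqrt{\kappa(k)}$, the triad therefore contributes
\begin{equation}\label{three}
\dot z_k=-c\,z_pz_q,\qquad \dot z_p=c\,z_k\bar z_q,\qquad \dot z_q=c\,z_k\bar z_p,
\end{equation}
where the \textit{coupling constant} is
\begin{equation}\label{coupling}
c=(p\times q)\left(|p|^{-2}-|q|^{-2}\right)\sqrt{\kappa(p)\kappa(q)/\kappa(k)} .
\end{equation}

We need the size of $c$ when one member is a long wave.

\begin{lem}\label{long}
Let $K\subset(0,\infty)^2$ be compact. There is $h_0>0$ such that, for every $k\in K$, the curve $C(k)$ contains an arc $q=(x(y),y)$, $|y|\leq h_0$, through the origin with the following properties. For $y\neq0$, let $k'=k-q$, and let $p=\pm q$ have positive first coordinate. Then $k=k'+p$ if $y<0$, and $k'=k+p$ if $y>0$. With implied constants depending only on $K$,
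\[
|p|\asymp|y|,\qquad \kappa(p)\asymp|y|^3,\qquad |c|\asymp|y|^{1/2}.
\]
Moreover, $\kappa(p)\leq|p|^3/(|k||k'|)$.
\end{lem}

\begin{proof}
The implicit function theorem applied to (\ref{quartic}) gives
\[
x(y)=-2ab\,|k|^{-4}y^3+O(y^4),
\]
uniformly on $K$. This determines the sign of $x$ and gives the first two estimates. Also $|p\times k|=|p\times k'|=|xb-ya|\asymp|y|$. By (\ref{coupling}), $|c|\asymp|y|\cdot|y|^{-2}\cdot|y|^{3/2}$. Finally, $\Omega(p)=|\Omega(k)-\Omega(k')|\leq|1/k-1/k'|=|p|/(|k||k'|)$.
\end{proof}

\subsection{A Trilinear Estimate}

Let $\cR$ be the set of ordered triples $(p,q,r)$ of nonzero vectors in $\Z^2$, not all zonal, with $p+q+r=0$ and $\Omega(p)+\Omega(q)+\Omega(r)=0$. Triples of zonal vectors have $p\times q=0$ and play no role in (\ref{RS}).

\begin{lem}\label{trilinear}
For nonnegative sequences $F,G,H\in\ell^2(\Z^2)$,
\[
\sum_{\cR}F_pG_qH_r\leq8\,\|F\|\,\|G\|\,\|H\|.
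\]
\end{lem}

\begin{proof}
If $p$ is zonal, the triple has the form $((0,-2b),(a,b),(-a,b))$. Such triples contribute at most $(\sup F)\|G\|\|H\|$. The cases where $q$ or $r$ is zonal are the same.

For the remaining triples, let $I_r=\sum F_pG_q$, summed over those with third member $r$. Expand $\sum_rI_r^2$ as a sum over pairs of triples $(p,q,r)$ and $(p',q',r)$. The pairs with $p=p'$ contribute at most $\|F\|^2\|G\|^2$. In the other pairs we have $p\neq p'$ and $q\neq q'$, and $-r$ lies in both $C(p)\cap C(p')$ and $C(q)\cap C(q')$. By Proposition \ref{curves}, each value of $(p,p')$ occurs at most $16$ times, and so does each value of $(q,q')$. These pairs therefore contribute at most
\[
\left(\sum F_p^2F_{p'}^2\right)^{1/2}\left(\sum G_q^2G_{q'}^2\right)^{1/2}\leq16\,\|F\|^2\|G\|^2 .
\]
So $\|I\|\leq\sqrt{17}\,\|F\|\|G\|$, and $3+\sqrt{17}<8$.
\end{proof}

\subsection{Well-Posedness and Averaging}

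\begin{proof}[Proof of Theorem \ref{wp}]
If $p+q=k$, then $|p\times q|\leq|p||k|$. So the right sides of (\ref{full}) and (\ref{RS}) are bounded by $|k|$ times the enstrophy, and the terms with $|p|>M$ contribute at most $1/M$ of this bound. This allows us to pass to coefficientwise limits of solutions with bounded enstrophy.

\textbf{Trigonometric polynomials:}
Let $D$ be a common denominator of the numbers $\Omega(k)$ with $g_k\neq0$. Let $S$ consist of the zonal wavevectors of $g$ and all nonzonal $k\in\Z^2$ with $D\Omega(k)\in\Z$. The latter satisfy $1/D\leq|\Omega(k)|\leq1/|k|$, so $S$ is finite. Since $\Omega$ is additive on resonances and zonal amplitudes are constant, (\ref{RS}) restricts to an ordinary differential equation on $S$. For real $s$,
\begin{equation}\label{sob}
\frac12\frac{d}{dt}\|v\|_s^2=-\sum_{\cR}\frac{p\times q}{|p|^2}|r|^{2s}v_pv_qv_r
=-\frac12\sum_{\cR}\frac{p\times q}{|p|^2}\left(|r|^{2s}-|q|^{2s}\right)v_pv_qv_r ,
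\end{equation}
because $p\times q$ changes sign under any transposition of $p,q,r$. The last sum vanishes for $s=0$, and the first vanishes for $s=-1$. So energy and enstrophy are conserved, and the solution is global.

Let $m=\min(|q|,|r|)$ and $M=\max(|q|,|r|)$. Then $|p\times q|\leq|p|m$ and $M-m\leq|p|$. For $s>0$ we have $M^{2s}-m^{2s}\leq C_s(M-m)M^{2s-1}$, so the last coefficient in (\ref{sob}) is $O_s(M^{2s})$. At least two of $p,q,r$ have length at least $M/2$. Lemma \ref{trilinear} now bounds (\ref{sob}) by $C_s\|v\|_0\|v\|_s^2$, which gives the second inequality in (ii).

\textbf{Differences:}
Let $v,v'$ be any two solutions, and put $w=v-v'$. Then
\[
\frac12\frac{d}{dt}\|w\|_{-1}^2=-\sum_{\cR}\frac{p\times q}{|p|^2|r|^2}\left(v_pw_qw_r+w_pv'_qw_r\right),
\]
and the sum converges absolutely by Lemma \ref{trilinear}. The second part vanishes on exchanging $p$ and $r$. In the first part, symmetrizing in $q$ and $r$ gives a coefficient of absolute value
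\[
\frac{|p\times q|}{2|p|^2}\cdot\frac{M^2-m^2}{m^2M^2}\leq\frac{1}{|q||r|}.
\]
So the right side is at most $8\|v\|_0\|w\|_{-1}^2$ in absolute value. This proves uniqueness and hence (i). It also proves the first inequality in (ii) whenever $v$ conserves enstrophy.

\textbf{General data:}
The solutions starting from the Fourier truncations of $g$ form a Cauchy sequence in $H^{-1}$, locally uniformly in time. Their limit $v$ is a solution and conserves energy. By Fatou's lemma, it satisfies the $H^s$ bound and $\|v(t)\|_0\leq\|g\|_0$ for all $t\in\R$. Solving backward from time $t$ and using uniqueness, we get $\|v(t)\|_0=\|g\|_0$.

\textbf{Averaging:}
Each $v_k^\beta$ is bounded and Lipschitz, uniformly in $\beta$. Any sequence $\beta\to\infty$ thus has a subsequence along which every coefficient converges locally uniformly. In the integrated form of (\ref{full}), each nonresonant term tends to zero by the Riemann-Lebesgue lemma, and the tails are uniformly small. So the limit solves (\ref{RS}) and equals $v$. By Dini's theorem, $\sum_{|k|\leq M}|v_k(t)|^2\to\|g\|_0^2$ uniformly on $[0,T]$ as $M\to\infty$. Since $\|v^\beta(t)\|_0=\|g\|_0$, the convergence takes place in $C([0,T];L^2)$.
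\end{proof}

%%%%%%%%%%%%%%%%%%%%

\section{The Cascade}

\subsection{Chains of Triads}

A \textit{chain} of length $n$ consists of distinct modes $k_0,\dots,k_n$ and $p_1,\dots,p_n$ forming the triads
\[
k_1=k_0+p_1,\qquad k_{j-1}=k_j+p_j\quad(2\leq j\leq n).
\]
Thus $p_1$ is absorbed and the other $p_j$ are emitted. Let $c_j$ be the absolute value of the $j$th coupling constant. Suppose that the chain lies in a closed set, and that no other triad of that set meets it. For $\rho>0$ and $\theta\in\R$, substitute
\begin{equation}\label{ansatz}
z_{k_j}(t)=\rho\,e^{i\theta}A_j(\rho t),\qquad z_{p_j}(t)=\pm\rho\,B_j(\rho t),
\end{equation}
with $A_j$ and $B_j$ real. The sign is that of the $j$th coupling constant when $j\geq2$, and the opposite one when $j=1$. By (\ref{three}), the resonant system on the chain becomes
\begin{equation}\label{chain}
\begin{aligned}
\dot A_0&=-c_1B_1A_1,\qquad \dot B_1=-c_1A_0A_1,\\
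\dot A_j&=c_jB_jA_{j-1}-c_{j+1}B_{j+1}A_{j+1}&&(1\leq j\leq n),\\
\dot B_j&=c_jA_{j-1}A_j&&(2\leq j\leq n),
\end{aligned}
\end{equation}
where the term with index $n+1$ is omitted.

Let $n$ be odd and all $c_j>0$. Define the unit vector $e\in\R^n$ by $e_1>0$ and
\begin{equation}\label{dark}
e_j=0,\qquad c_je_{j-1}=c_{j+1}e_{j+1}\qquad(j=2,4,\dots,n-1).
\end{equation}
If $c_n$ is small enough compared with $c_2,\dots,c_{n-1}$, then $e$ is concentrated on its last coordinate. The next proposition moves the wave from $A_0$ into the state $e$.

\begin{prop}\label{transfer}
Fix an odd $n\geq3$, a number $0<\delta<1$, and a compact interval $I\subset(0,\infty)$. There is $\gamma_0>0$ such that, whenever $c_2,\dots,c_n\in I$ and $0<c_1<\gamma_0$, the system \textup{(\ref{chain})} has a solution on $[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] At $t=0$, we have $A_0=B_1=\sqrt{1-\delta^2}$, and all other variables have absolute value at most $2\delta$.
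\item[(ii)] As $t\to\infty$, the solution converges exponentially to an equilibrium with $A_0=B_1=0$, $(A_1,\dots,A_n)=e$, and $B_j^2\leq2$ for all $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\gamma=c_1$. All constants below depend only on $n$, $\delta$, and $I$.

\textbf{Reduction:}
For $A=(A_1,\dots,A_n)\in\R^n$ and $2\leq j\leq n$, set
\[
B_j(A)=\Big(\delta^2+\sum_{i\geq j}A_i^2\Big)^{1/2}.
\]
Let $M(A)$ be the skew-symmetric tridiagonal matrix with $M_{j,j-1}=c_jB_j(A)$, and let $d=(1,0,\dots,0)$. Consider the equation
\begin{equation}\label{reduced}
\dot A=M(A)A+\gamma\,m\,d,\qquad m=1-|A|^2 .
\end{equation}
Its solutions satisfy
\[
\dot m=-2\gamma mA_1,\qquad \frac{d}{dt}\sum_{i\geq j}A_i^2=2c_jB_j(A)A_{j-1}A_j\quad(j\geq2).
\]
So a solution with $m>0$ gives a solution of (\ref{chain}), on setting $A_0=B_1=\sqrt m$ and $B_j=B_j(A)$. It suffices to find a solution of (\ref{reduced}) with $|A(0)|=\delta$ that converges exponentially to $e$.

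\textbf{The line of equilibria:}
Let $P$ be the orthogonal projection onto $e^\perp$, and write
\[
A=\sqrt{1-m-|u|^2}\;e+u,\qquad u\in e^\perp .
\]
We use $(m,u)$ as coordinates on the region $0\leq m\leq1-\delta^2$, $|u|\leq u_0$. Here $u_0>0$ is a constant so small that $A$ is smooth in $(m,u)$ and $A_1(m,u)\geq\delta e_1/2$ on this region.

The odd coordinates of $M(A)e$ vanish. For even $j$ we have $A_j=u_j$, and (\ref{dark}) gives
\[
(M(A)e)_j=c_je_{j-1}(B_j-B_{j+1})=\frac{c_je_{j-1}\,u_j^2}{B_j+B_{j+1}} .
\]
Hence $M(A)e=O(|u|^2)$. In particular, the matrix $M(\sqrt{1-m}\,e)$ annihilates $e$. Its rank is at least $n-1$, because its subdiagonal entries are nonzero. It therefore restricts to an invertible skew-symmetric operator $S(m)$ on $e^\perp$, which depends smoothly on $m$. Equation (\ref{reduced}) takes the form
\begin{equation}\label{slowfast}
\dot m=-2\gamma mA_1(m,u),\qquad \dot u=S(m)u+R(m,u)+\gamma m\,Pd,
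\end{equation}
where $R$ is smooth, independent of $\gamma$, and $O(|u|^2)$. Write $R=R_2+O(|u|^3)$, with $R_2(m,u)$ quadratic in $u$.

\textbf{An approximately invariant curve:}
With primes denoting $d/dm$, define
\begin{align*}
U_1(m)&=-m\,S(m)^{-1}Pd,\\
U_2(m)&=-S(m)^{-1}\big(R_2(m,U_1)+2mA_1(m,0)\,U_1'\big),
\end{align*}
and $U=\gamma U_1+\gamma^2U_2$. Both $U_1$ and $U_2$ are smooth and $O(m)$. They are chosen so that the terms of order $\gamma$ and $\gamma^2$ cancel in
\[
\mathcal E=SU+R(m,U)+\gamma m\,Pd+2\gamma mA_1(m,U)\,U' .
\]
Every remaining term contains a factor of $m$, so $\mathcal E=O(\gamma^3m)$.

\textbf{An invariant curve:}
Put $w=u-U(m)$. By (\ref{slowfast}),
\[
\dot w=Sw+\big(R(m,u)-R(m,U)\big)+2\gamma m\big(A_1(m,u)-A_1(m,U)\big)U'+\mathcal E .
\]
In the tube $|w|\leq\gamma m$, both $u$ and $U$ are $O(\gamma m)$. For small $\gamma$ the tube lies in our coordinate region, and there
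\[
\dot w=Sw+O(\gamma m|w|+\gamma^3m).
\]
Since $-\dot m\asymp\gamma m$, we may use $m>0$ as the independent variable. The term $Sw$ is orthogonal to $w$, so
\begin{equation}\label{gron}
\left|\frac{d}{dm}|w|^2\right|\leq C\,|w|\left(|w|+\gamma^2\right).
\end{equation}

For small $\mu>0$, start at $m=\mu$ with $w=0$, and follow the orbit toward increasing $m$. As long as it stays in the tube, (\ref{gron}) and Gr\"onwall's inequality give
\begin{equation}\label{tube}
|w(m)|\leq C'\gamma^2m,
\end{equation}
with $C'$ independent of $\mu$. If $C'\gamma<1$, the orbit cannot reach the wall of the tube, so it continues to $m=1-\delta^2$. Now let $\mu\to0$. By the Arzel\`a-Ascoli theorem, a subsequence converges locally uniformly to an orbit that is defined for $0<m\leq1-\delta^2$ and satisfies (\ref{tube}).

Parametrize this orbit by time, with $m(0)=1-\delta^2$. Since $-\dot m\asymp\gamma m$, it exists for all $t\geq0$, and $m\to0$ exponentially. Since $u=O(\gamma m)$, we conclude that $A\to e$ exponentially.
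\end{proof}

\subsection{Construction of the Cascade}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau>0$ be a small number, to be fixed at the end in terms of $f$ and $\eps$. We attach one chain to each mode $k_0=(a,b)$ of $f$. We describe the case $b>0$; the case $b<0$ is its mirror image. Write $f_{k_0}=\sqrt a\,\rho\,e^{i\theta}$.

At the $j$th step we apply Lemma \ref{long} with $k=k_{j-1}$ and a parameter $y=y_j$, and we set $k_j=k'$ and $p_j=p$. The parameters will satisfy
\begin{equation}\label{ranges}
y_1\in[h'',2h''],\qquad -y_j\in[h,2h]\quad(1<j<n),\qquad -y_n\in[h',2h'],
\end{equation}
with $0<h',h''\leq h$. We first fix the constants, in the order below, so that each conclusion holds for \textit{all} choices in (\ref{ranges}).

\begin{enumerate}
\item Take $Y\geq\max(1/\eps,1/\tau)$, and let $K=[a/2,2a]\times[b/2,b+3Y]$. Points of $K$ have length at least $1/2$.

\item Take $n$ odd and large, and put $h=Y/(n-2)$. While the chain stays in $K$, each step changes the first coordinate by $O_K(h^3)$, and $nh^3\to0$ as $n\to\infty$. The second coordinate stays between $b-2h$ and $b+2(n-1)h$. So, for large $n$, induction shows that every $k_j$ lies in $K$ and that
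\begin{equation}\label{geom}
|k_n|\geq Y,\qquad p_j\in J_\eps\quad(1\leq j\leq n),\qquad \sum_j\kappa(p_j)\leq\tau .
\end{equation}
The cusp condition follows from the last assertion of Lemma \ref{long}.

\item We have $c_2,\dots,c_{n-1}\asymp h^{1/2}$ and $c_n\asymp(h')^{1/2}$. By (\ref{dark}), $e_j/e_n=O_{K,n}((h'/h)^{1/2})$ for $j<n$. Take $h'$ so small that $1-e_n^2\leq\tau$. There is now a compact interval $I\subset(0,\infty)$, independent of $h''$, that contains all possible values of $c_2,\dots,c_n$.

\item Take $\delta$ small. Then take $h''$ so small that $c_1\asymp(h'')^{1/2}$ is less than the number $\gamma_0(n,\delta,I)$ of Proposition \ref{transfer}. Consider the solution given by that proposition and (\ref{ansatz}). The weight $|k|^{-1}e^{|k|}\sqrt{\kappa(k)}$ is $O_K(1)$ at each $k_j$ and $O_K(|y_j|^{1/2})$ at $p_j$. So, by part (i), the chain contributes
\[
O_K\big(\rho\,(n\delta+(h'')^{1/2})\big)
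\]
to the left side of (\ref{close}). We choose $\delta$ and $h''$ so that this is at most $\tau$.
\end{enumerate}

Now we choose the modes themselves. Begin with the closed set of modes of $f$. By Proposition \ref{curves}, each step has infinitely many rational choices satisfying (\ref{ranges}). By Lemma \ref{extend}, all but finitely many of them produce oblique modes, keep the set closed, and create only the intended triad. Building the chains one after another, we obtain a closed set whose triads form disjoint chains, one for each mode of $f$. Let $L$ be a common denominator of all the coordinates.

By Section \ref{threewave}, the sum of the solutions (\ref{ansatz}) over the chains is a solution $v$ of (\ref{RS}) on $\T_L^2$. Let $g=v(0)$. The left side of (\ref{close}) is $O_f(\tau)$, and $v(t)$ converges exponentially to a steady state $v_\infty$.

Consider one chain in this steady state. By (\ref{geom}), its energy outside $J_\eps$ is at most
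\[
2\rho^2\sum_{j=1}^ne_j^2\,\Omega(k_j)\leq2\rho^2\left(\frac1Y+2(1-e_n^2)\right)\leq6\rho^2\tau .
\]
Its enstrophy outside $\pm k_n$ is at most
\[
2\rho^2\Big(\sum_{j<n}e_j^2\,\kappa(k_j)+2\sum_j\kappa(p_j)\Big)\leq4\rho^2(a+1)\tau .
\]
The total energy and enstrophy of $v_\infty$ are those of $g$, and they differ from those of $f$ by $O_f(\tau)$. So, for small $\tau$, condition (\ref{close}) holds and $v_\infty$ is $\eps$-separated. This proves (a).

Being $\eps$-separated is an open condition in $L^2(\T_L^2)$, and it depends only on the absolute values of the Fourier coefficients. Take a ball of $\eps$-separated fields centered at $v_\infty$, and choose $T$ so that $v(t)$ lies in the ball of half the radius for all $t\geq T$. Since $|\zeta_k^\beta|=|v_k^\beta|$, part (b) follows from Theorem \ref{wp}(iii), rescaled to $\T_L^2$.
\end{proof}

\subsection{Diffuse Data and Generic Data}

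\begin{proof}[Proof of Corollary \ref{diffuse}]
Delete from $f$ the wavevectors on the axes, and also every mode that shares a triad with another mode of $f$. Such a triad lies in $N^{-1}\Z^2$, and its members have length at most $2\Gamma$. By Lemma \ref{count}, we delete $o(N^2)$ wavevectors. By the Cauchy-Schwarz inequality and the bound on $\sum|f_k|^4$, they carry enstrophy $o(1)$, uniformly in $f$. They also carry energy $o(1)$, because $|k|\geq1$. What remains is free. Apply Theorem \ref{main} to it with $\eps/4$ in place of $\eps$, noting that the norm in (\ref{close}) dominates both $\|\cdot\|_0$ and $\|\cdot\|_{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $G_M$ be the set of $g\in H^s$ with $\sup_{t\geq0}\|v(t)\|_s>M$. By Theorem \ref{wp}(ii), each coefficient $v_k(t)$ depends continuously on $g$. Hence $\|v(t)\|_s$ is lower semicontinuous in $g$, and $G_M$ is open. We show that its closure contains every trigonometric polynomial $g$.

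Apply Theorem \ref{main} to $f=\cos(x+y)$. This gives a solution $w$ of (\ref{RS}) on some $\T_L^2$, with finitely many modes, all oblique, such that
\[
\|w(0)\|_s=O_s(1),\qquad \lim_{t\to\infty}\|w(t)\|_s\gg\eps^{-s}.
\]
For $\rho>0$ and a positive integer $N$, the function $\tilde w=\rho\,w(NLx,NLy,\rho t)$ is a solution on $\T_1^2$ whose norm grows by the same factor. Both coordinates of each of its wavevectors have absolute value at least $N$.

The solution $v$ starting from $g$ has its wavevectors in a finite symmetric set $S$. A nonzonal $p\in S$ resonates only with vectors in the bounded set $\pm C(p)$. A zonal vector $(0,m)\in S$ resonates only with zonal vectors and with vectors whose second coordinate is $\pm m/2$. So, for large $N$, no resonance involves both a wavevector of $v$ and one of $\tilde w$. Then $v+\tilde w$ is a solution, and $\|v(t)+\tilde w(t)\|_s\geq\|\tilde w(t)\|_s$. Choosing $\eps$, then $N$, and then $\rho$, we make $\|\tilde w(0)\|_s$ as small as we like while $\sup_t\|\tilde w(t)\|_s>M$.

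Thus each $G_M$ is open and dense, and the first assertion follows from Baire's theorem. For $s>1$, Theorem \ref{wp}(iii) gives $\liminf_{\beta\to\infty}\|\zeta^\beta(t)\|_s\geq\|v(t)\|_s$ for every $t\geq0$. This proves the second assertion.
\end{proof}

%%%%%%%%%%%%%%%%%%%%

\section{Special Case: Resonant Wavevectors with Fixed Zonal Wavenumber}

Equation (\ref{cassini}) has integer solutions coming from a Pell equation, and they give Theorem \ref{vertical}.

\begin{proof}[Proof of Theorem \ref{vertical}]
By symmetry, assume $a>0$. For $j\geq1$, define positive integers $u$ and $w$ by
\[
u+w\sqrt{a^2+1}=\left(2a^2+1+2a\sqrt{a^2+1}\right)^j .
\]
Then $u^2-(a^2+1)w^2=1$ and $2a\mid w$, so $u$ is odd. Put
\[
\xi=u+w,\qquad \eta=aw,\qquad b=1+\tfrac12(a^2+1)\,w\,\xi .
\]
The Pell equation says that $\xi^2-\eta^2-1=2w\xi$. Therefore
\begin{align*}
(\xi^2+\eta^2)^2+2(\xi^2-\eta^2)-3&=(\xi^2-\eta^2-1)(\xi^2-\eta^2+3)+4\xi^2\eta^2\\
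&=2w\xi(2w\xi+4)+4a^2w^2\xi^2=8bw\xi ,
\end{align*}
and (\ref{cassini}) holds.

Since $\xi$ is odd and $\eta$ is even, $q=(a+ib)(1+\xi+i\eta)/2$ is an integer point of $C((a,b))$. Its first coordinate is $a(1+\xi-bw)/2$, which is negative because $b>\xi$ and $w\geq2$. So neither $q$ nor $(a,b)-q$ is zonal, and we have a triad. It is primitive because $b\equiv1\pmod a$. Finally, $b\to\infty$ as $j\to\infty$.
\end{proof}

For $j=1$ and $a=1,2$, the construction gives
\[
(1,11)+(8,-34)=(9,-23),\qquad (2,131)+(510,-925)=(512,-794).
\]
Up to reflection, both triads appear in the table of \cite{HAWB}.

%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{99}

\bibitem{BMN} A.~Babin, A.~Mahalov, and B.~Nicolaenko, \textit{Global regularity of 3D rotating Navier-Stokes equations for resonant domains}, Indiana Univ. Math. J., 48 (1999), pp.~1133--1176.

\bibitem{Balk} A.~M. Balk, \textit{A new invariant for Rossby wave systems}, Phys. Lett. A, 155 (1991), pp.~20--24.

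\bibitem{BNZ} A.~M. Balk, S.~V. Nazarenko, and V.~E. Zakharov, \textit{On the nonlocal turbulence of drift type waves}, Phys. Lett. A, 146 (1990), pp.~217--221.

\bibitem{BTS} K.~Bergmann, H.~Theuer, and B.~W. Shore, \textit{Coherent population transfer among quantum states of atoms and molecules}, Rev. Mod. Phys., 70 (1998), pp.~1003--1025.

\bibitem{BH} M.~D. Bustamante and U.~Hayat, \textit{Complete classification of discrete resonant Rossby/drift wave triads on periodic domains}, Commun. Nonlinear Sci. Numer. Simul., 18 (2013), pp.~2402--2419.

\bibitem{Chen} X.~Chen, \textit{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao, \textit{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math., 181 (2010), pp.~39--113.

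\bibitem{CNQ} C.~Connaughton, S.~Nazarenko, and B.~Quinn, \textit{Rossby and drift wave turbulence and zonal flows: the Charney-Hasegawa-Mima model and its extensions}, Phys. Rep., 604 (2015), pp.~1--71.

\bibitem{Fj} R.~Fj{\o}rtoft, \textit{On the changes in the spectral distribution of kinetic energy for twodimensional, nondivergent flow}, Tellus, 5 (1953), pp.~225--230.

\bibitem{Hani} Z.~Hani, \textit{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal., 211 (2014), pp.~929--964.

\bibitem{HCB} J.~Harris, C.~Connaughton, and M.~D. Bustamante, \textit{Percolation transition in the kinematics of nonlinear resonance broadening in Charney-Hasegawa-Mima model of Rossby wave turbulence}, New J. Phys., 15 (2013), 083011.

\bibitem{HAWB} U.~Hayat, S.~Amanullah, S.~Walsh, and M.~D. Bustamante, \textit{Discrete resonant Rossby/drift wave triads: an explicit parameterisation and a fast direct numerical search algorithm}, arXiv:1804.03092.

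\bibitem{HB} D.~R. Heath-Brown, \textit{The density of rational points on curves and surfaces}, Ann. of Math., 155 (2002), pp.~553--598.

\bibitem{KY} N.~Kishimoto and T.~Yoneda, \textit{A number theoretical observation of a resonant interaction of Rossby waves}, Kodai Math. J., 40 (2017), pp.~16--20.

\bibitem{Kopp} G.~S. Kopp, \textit{The arithmetic geometry of resonant Rossby wave triads}, SIAM J. Appl. Algebra Geom., 1 (2017), pp.~352--373. Statement numbers refer to arXiv:1605.04637.

\bibitem{Kr} R.~H. Kraichnan, \textit{Inertial ranges in two-dimensional turbulence}, Phys. Fluids, 10 (1967), pp.~1417--1423.

\bibitem{KM} S.~Kuksin and A.~Maiocchi, \textit{The limit of small Rossby numbers for randomly forced quasi-geostrophic equation on $\beta$-plane}, Nonlinearity, 28 (2015), pp.~2319--2341.

\bibitem{LG} M.~S. Longuet-Higgins and A.~E. Gill, \textit{Resonant interactions between planetary waves}, Proc. Roy. Soc. London Ser. A, 299 (1967), pp.~120--140.

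\bibitem{PZ} A.~N. Pushkarev and V.~E. Zakharov, \textit{Turbulence of capillary waves: theory and numerical simulation}, Phys. D, 135 (2000), pp.~98--116.

\bibitem{Rh} P.~B. Rhines, \textit{Waves and turbulence on a beta-plane}, J. Fluid Mech., 69 (1975), pp.~417--443.

\bibitem{Sch} S.~Schochet, \textit{Fast singular limits of hyperbolic PDEs}, J. Differential Equations, 114 (1994), pp.~476--512.

\bibitem{YY} M.~Yamada and T.~Yoneda, \textit{Resonant interaction of Rossby waves in two-dimensional flow on a $\beta$ plane}, Phys. D, 245 (2013), pp.~1--7.

\bibitem{Zyg} A.~Zygmund, \textit{On Fourier coefficients and transforms of functions of two variables}, Studia Math., 50 (1974), pp.~189--201.

\end{thebibliography}

\end{document}
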